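\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\cand}{\mathcal{C}}
\newcommand{\iref}[1]{I.\ref{#1}}

\begin{document}
\title{\Large Explicit Dynamic Planar Convex Hulls\\ in Near-Logarithmic Worst-Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We give a deterministic linear-space data structure that keeps the convex hull of $n$ planar points \textit{explicit}, as a search tree over its edges, under insertions and deletions in $\bigO(\log n\,(\log\log n)^3)$ \textit{worst-case} time per update. The area, the perimeter and the number of vertices of the hull are available in constant time, the standard hull queries take $\bigO(\log n)$ time, and $k$ consecutive vertices are reported in $\bigO(\log n+k)$ time. The best previous update time for an explicit hull was the $\bigO(\log^2 n)$ bound of Overmars and van Leeuwen from 1981. The method resembles the deferred attrition of catenable priority queues for skylines. Two hulls are catenated without searching for their bridge, and the parts that become hidden are left assembled in place. The same bound follows for the number of maximal points of a planar set and for the area they dominate.
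\end{abstract}

\section{Introduction}\label{sec:intro}

We consider a set $P$ of $n$ points in the plane that changes by insertions and deletions, and we ask for its convex hull after every update. The hull is \textit{explicit} if the edges of its upper part, and likewise of its lower part, are the leaves, in order, of a binary search tree of height $\bigO(\log n)$. Every node of the tree stores the number and the total weight of the edges below it, where the weight of an edge is any quantity computable from its endpoints in constant time. A structure that only answers certain queries about the hull is called \textit{implicit}.

An explicit hull gives the area and the perimeter at its root, and it supports binary search and traversal along the boundary. The difficulty is that one deletion may expose almost all of $P$, so the exposed part must have been assembled while it was hidden. We work in the real RAM, measure space in words, and bound the time of every single operation.

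\paragraph{Previous Results}
Overmars and van Leeuwen~\cite{OL81} maintain an explicit hull in $\bigO(\log^2 n)$ worst-case time per update. They keep $P$ in a balanced tree ordered by $x$-coordinate, and at each of the $\bigO(\log n)$ nodes above an updated point they search for the \textit{bridge} between the hulls of the two children. Faster explicit structures are known for restricted updates, such as insertions only~\cite{P79}, deletions only~\cite{HS92}, and updates at the ends of a simple path~\cite{BBW24}. For arbitrary updates, van der Hoog, Reinst\"adtler and Rotenberg~\cite{HRR26} record in 2026 that the bound of~\cite{OL81} is still the best known.

The faster fully dynamic structures are implicit and amortized. Chan~\cite{C01} obtains $\bigO(\log^{1+\epsilon}n)$ and Brodal and Jacob~\cite{BJ19} obtain $\bigO(\log n)$ amortized update time, with extreme point and tangent queries in $\bigO(\log n)$ time. Chan~\cite{C12} supports line intersection queries with expected query and amortized update time $2^{\bigO(\sqrt{\log\log n\log\log\log n})}\log n$. Brodal and Jacob prove that insertions need $\Omega(\log n)$ time when extreme point queries take $\bigO(n^{1-\epsilon})$ time. They ask whether logarithmic updates are possible in the worst case, whether they are compatible with $\bigO(\log n)$ time line intersection, and whether $k$ consecutive vertices can be reported in $\bigO(\log n+k)$ time~\cite[Section 12]{BJ19}.

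For skylines the second logarithm can be avoided~\cite{BT11}. Kejlberg-Rasmussen, Tsakalidis and Tsichlas~\cite{KTT12} do so by making Sundar's priority queues with attrition~\cite{S89} catenable and persistent. Catenating two queues \textit{attrites} the dominated elements of the first, but nobody searches for them. They stay in place, and buffers that are serviced ahead of need keep the queue usable. A node of the Overmars--van Leeuwen tree is then recomputed in constant time. Convex hulls are not considered in~\cite{KTT12}.

\paragraph{Our Results}
In Section~\ref{sec:buffers} we build \textit{sliceable buffers}, which maintain a small point set and return the hull of its intersection with a few halfplanes in sublinear time.

In Section~\ref{sec:attrition} we develop deferred attrition for hulls. Each bridge is replaced by a \textit{fence}, a line with polylogarithmically many points above it on either side, and these points are buffered. A point is accounted for only at the highest fence that it lies above. What such points hide is marked along two paths of the tree and is otherwise left as it is. The explicit hull is then assembled by constant-time catenations.

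In Section~\ref{sec:dynamic} we maintain the fences and obtain our main result, Theorem~\ref{thm:main}: an explicit hull in linear space with deterministic $\bigO(\log n(\log\log n)^3)$ worst-case update time. To our knowledge this is the first improvement of the bound of~\cite{OL81} that keeps the hull explicit and the guarantee worst-case. It answers the three questions of~\cite{BJ19} with a single structure, up to a factor $(\log\log n)^3$ in the update time. The constants are very large and we do not optimize them.

From~\cite{KTT12} we take the aim of avoiding a search at every node, not a particular lemma. Storing a point at the highest node it reaches recalls priority search trees~\cite{M85} and the interval tree of~\cite{C01}. The points above a fence play the role of a conflict list in a shallow cutting~\cite{M92}, and counting how often a subtree is hidden follows segment trees for the measure problem~\cite{LW81}. Other tools are credited where they are used.

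\section{Preliminaries}\label{sec:prel}

\paragraph{Directions}
It suffices to treat the upper hull. Of the points with a common $x$-coordinate we keep only the highest in the structure and the others in a search tree, which at most doubles the number of updates. We replace each $y$ by $y+\varepsilon x^2$ for a positive infinitesimal $\varepsilon$. Then no three points are collinear, and the vertices of the upper hull are exactly the corners of the original one. All our tests are signs of polynomials of constant degree, so they still take constant time. Weights use the original coordinates.

A \textit{direction} is a real number $t$. We say that $p$ \textit{beats} $q$ at $t$, and write $p\succ_t q$, if $(y_p+tx_p,\,x_p)$ is lexicographically larger than $(y_q+tx_q,\,x_q)$. If $x_p>x_q$, then $p$ beats $q$ exactly when $t$ is at least a certain \textit{breakpoint} $\tau(p,q)$. We repeatedly use that \textit{two points change their order at most once}. The first point of a set $Y$ in the order $\succ_t$ is $\tp_t(Y)$. A \textit{halfplane} is a set $\{p: p\succeq_t z\}$ or its complement.

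\paragraph{Persistent Chains}
Intervals of directions have the form $[\alpha,\beta)$ and may be unbounded or empty. The \textit{chain} of $Y$ on an interval $I$ is the sequence of distinct points $\tp_t(Y)$, $t\in I$. The chain on $\mathbb{R}$ is the upper hull. We store a chain as its first point, its last point and a leaf-oriented AVL tree of its edges. A node stores its first and last edge and the number and weight of its edges. Nodes are copied, never modified~\cite{DSST89}, and unreachable nodes are released incrementally by reference counting. For chains of at most $m$ points, finding $\tp_t$, restricting to a subinterval and joining take $\bigO(\log m)$ time.

To \textit{catenate} two chains, we put their trees under $\bigO(1)$ new nodes without rebalancing. If the last point of the first chain differs from the first point of the second, an edge between them is placed in the middle. Empty trees are omitted. This takes constant time and adds at most two to the height.

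\begin{lemma}\label{lem:merge}
Let $Y_1,Y_2$ be disjoint sets of at most $m$ points whose chains on $I$ are given. Suppose that the directions $t\in I$ with $\tp_t(Y_1\cup Y_2)\in Y_1$ form a prefix of $I$. Then the chain of $Y_1\cup Y_2$ on $I$ can be computed in $\bigO(\log^2 m)$ time, using $\bigO(\log m)$ new nodes.
\end{lemma}
\begin{proof}
We can test whether a direction lies in the prefix in $\bigO(\log m)$ time. Binary search over the breakpoints of the first chain, and then over those of the second, confines the end of the prefix to an interval on which both tops are constant. The end is an endpoint of this interval or the breakpoint of these two points. Restrict the chains there and join them.
\end{proof}

\paragraph{Separated Hulls}
The outer common tangents of two disjoint convex polygons with at most $m$ vertices, and hence the hull of their union, can be found in $\bigO(\log m)$ time~\cite{OL81,KS95}. A \textit{bucket} is the structure of~\cite{OL81}: a balanced tree ordered by $x$ with the persistent hull at every node. It takes linear space and $\bigO(\log^2 m)$ time per update. Given two point sets separated by a vertical line, a line that leaves at most half of each set strictly on either side can be found in linear time~\cite{Meg85}.

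\paragraph{Resetting the Largest Counter}
\begin{lemma}[\cite{DS87,LO88}]\label{lem:cups}
Consider $M$ counters, initially zero. In each step they are increased by at most $a$ in total, and then a largest one is reset to zero. No counter ever exceeds $a(2+\ln M)$.
\end{lemma}
The usual proof shows that after each step the $j<M$ largest counters sum to at most $aj(1+H_{M-1}-H_j)$, where $H_j$ is the $j$-th harmonic number. Further resets preserve this, so counters may also be destroyed or created with value zero. If the counters are grouped by value in a sorted linked list, then incrementing by one, resetting and finding a largest counter take constant time.

\section{Sliceable Buffers}\label{sec:buffers}

A \textit{buffer} of capacity $m$ stores a set $S$ of at most $m$ points and supports the following operations.
\begin{description}
\item \textsc{Build}$(S)$ creates the buffer. \textsc{Insert}$(p)$ and \textsc{Delete}$(p)$ update it.
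\item \textsc{Slice}$(H_1,\dots,H_j)$ returns a \textit{view} of $S\cap H_1\cap\dots\cap H_j$ for halfplanes $H_i$. A view stores the hull of its set. It has insertions and deletions of its own, up to capacity $m$, and is unaffected by later changes to the buffer.
\item \textsc{Sketch}$(D)$ returns a small weighted subset of $S$ for approximate counting.
\end{description}

The set is kept in a persistent \textit{partition tree} in the style of Willard~\cite{W82}. An internal node has a vertical line, a non-vertical line and one child for each of the four quadrants. Points on a line go to the right or upper side. The leaves are buckets. The \textit{size} of a node is the number of its points. We maintain two invariants.
\begin{enumerate}[{I}.1)]
\item\label{in:hull} Every node stores its size and the convex hull of its points.
\item\label{in:bal} The size of a child is at most $0.26$ times the size of its parent. Internal nodes are nonempty, and leaves have size less than $1000$.
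\end{enumerate}
The hull of a node of size $s$ is computed from those of its children in $\bigO(\log s)$ time and space. Nodes with sizes in $[2^i,2^{i+1})$ have disjoint point sets, so the whole tree takes linear space.

A halfplane \textit{splits} a node if it contains some but not all of its points. After a small perturbation its boundary meets at most three of the four quadrants of a node. It therefore splits at most $3^d$ nodes of depth $d$. By \iref{in:bal} it splits $\bigO(3^{\log_{1/0.26}m})=\bigO(m^{0.82})$ nodes in total.

\subsection{Operations}

\paragraph{\textsc{Build}} makes a leaf if $s=|S|<1000$. Otherwise it splits at the median $x$-coordinate, bisects both halves with one line, and recurses on the four parts. Each part has at most $s/4+3$ points. The time is $\bigO((s+1)\log m)$.

\paragraph{\textsc{Slice}} descends from the root and tests each node against the halfplanes using its hull. A node inside all halfplanes is shared with the buffer. A node outside one of them becomes an empty leaf. Any other node is split by some halfplane, and we recurse, or filter its points if it is a leaf, and recompute its hull. This takes $\bigO(j^2m^{0.82}\log m)$ time and creates $\bigO(jm^{0.82}\log m)$ words.

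The result is a partition tree of depth $\bigO(\log m)$, for which we no longer require \iref{in:bal}. An update of the view is routed to a bucket, and the hulls above it are recomputed, in $\bigO(\log^2m)$ time. A view always takes $\bigO(m)$ space. Indeed, a node that had size $s$ in the buffer and now has size $s'$ uses $\bigO(\log(2+s)+s'/(1+s))$ words. The first terms sum to $\bigO(m)$, and so do the second, because $s$ decreases geometrically along every path.

\paragraph{\textsc{Sketch}} takes one point of each nonempty node of depth $D$, weighted by the size of the node. It also takes all points in leaves of smaller depth, with weight one. For an intersection of $j$ halfplanes, only split nodes of depth $D$ cause an error in the count. The error is thus at most $j\,3^D\,0.26^Dm=j\,0.78^Dm$.

\paragraph{\textsc{Insert} and \textsc{Delete}} use an auxiliary operation \textsc{Batch}, which applies the net effect of $q$ updates to a tree and leaves the old tree intact. Let $b=\lceil\log_2m\rceil+1$ and $\gamma=1/(1000b)$. We route the updates to the leaves. A node is \textit{hit} if it receives at least one update and at least $\gamma$ times its size. In particular, every leaf that receives an update is hit. We call \textsc{Build} on the new point set of every highest hit node, and recompute the hulls above. The rebuilt nodes have total size at most $q/\gamma+q$, so \textsc{Batch} takes $\bigO(q\log^2m)$ time.

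A tree obtained from \textsc{Build} by at most $b$ batches satisfies \iref{in:bal}. To see this, consider an internal node that was last built with size $s\ge1000$. Since then it has received at most $s((1+\gamma)^b-1)\le s/500$ updates. So its size is at least $0.998s$, and each child has size at most $s/4+3+s/500\le0.255s$.

We schedule the batches on several time scales, following the approach of~\cite{NSW17}. Time is the number of updates to the buffer. Choose $L$ with $2^L=\Theta(m/\log^2m)$ and $L<b$. At each multiple $\sigma$ of $2^i$, for $0\le i\le L$, \textit{level} $i$ starts to compute a tree for the set at time $\sigma$, and it spreads this work over the next $2^i$ updates. Level $L$ calls \textsc{Build}. A level $i<L$ takes the newest finished tree of level $i+1$ and applies the at most $2^{i+2}$ missing updates as one batch. After every update, the \textit{current} tree is obtained from the newest finished tree of level $0$ by a batch of at most two updates. Initially all levels hold the tree made by \textsc{Build}. Slices and sketches use the current tree.

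\begin{theorem}\label{thm:buffer}
A buffer of capacity $m$ takes $\bigO(m)$ space and supports, in the worst case, \textsc{Build} in $\bigO((|S|+1)\log m)$ time, updates in $\bigO(\log^3m)$ time, and \textsc{Slice} with $j\ge1$ halfplanes in $\bigO(j^2m^{0.82}\log m)$ time. A view takes $\bigO(m)$ space and $\bigO(\log^2m)$ time per update. \textsc{Sketch}$(D)$ takes $\bigO(4^D)$ time, has weights at most $\max(1,0.26^Dm)$, and counts the points in any intersection of $j$ halfplanes with error at most $j\,0.78^Dm$.
\end{theorem}
\begin{proof}
Every tree arises from \textsc{Build} by at most $L+1\le b$ batches, so the invariants hold. Level $L$ costs $\bigO(m\log m/2^L)=\bigO(\log^3m)$ per update, and each of the other $\bigO(\log m)$ levels costs $\bigO(\log^2m)$. A tree of level $i$ that is held, or from which a held tree was derived, is $\bigO(2^i)$ updates old. So there are $\bigO(1)$ such trees per level. Each owns $\bigO(2^i\log^2m)$ words, which sums to $\bigO(m)$. The other bounds were shown above.
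\end{proof}

\section{Convex Hulls with Deferred Attrition}\label{sec:attrition}

In this section we describe the structure at a fixed moment and show that it contains the explicit hull. Assume that $|P|\le N$. Let $h$ be the least even integer that is at least $2\log_2N$ and at least a sufficiently large constant. We set
\[
\Delta=4h^{200},\qquad \kappa=6\Delta,\qquad \lambda=\Delta h,\qquad m=5\lambda .
\]
Thus $\log m=\bigO(\log\log N)$. All buffers have capacity $m$.

The \textit{base tree} is a leaf-oriented AVL tree whose leaves partition the $x$-axis into intervals. Its root-to-leaf paths have at most $h$ nodes. Let $P_w$ be the set of points in the interval of node $w$. Ancestors are always proper. An internal node $w$ has a \textit{fence}, consisting of a direction $t_w$ and two points $z_w\succeq_{t_w}z'_w$ that need not belong to $P$. It defines the sets
\[
K_w=\{p\in P_w: p\succeq_{t_w}z_w\}\quad\subseteq\quad B_w=\{p\in P_w: p\succeq_{t_w}z'_w\}.
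\]
For a leaf we put $K_w=B_w=P_w$. We maintain three further invariants.
\begin{enumerate}[{I}.1)]
\setcounter{enumi}{2}
\item\label{in:wit} For internal $w$, the set $K_w$ has at least $\kappa$ points in each child of $w$.
\item\label{in:size} For internal $w$, we have $|K_w|\le8\kappa<|B_w|\le12\kappa$.
\item\label{in:leaf} A leaf has at most $m$ points, and at least $\lambda$ unless it is the root.
\end{enumerate}

The \textit{home under $c$} of a point $p\in P_c$ is the highest node $w$ in the subtree of $c$ with $p\in K_w$. Its \textit{home} is its home under the root. Let $G_w$ be the set of points with home $w$. Let $X_w$ be the set of points of $B_w$ whose home is $w$ or lies below $w$. Each of these sets is the intersection of $B_w$ with at most $h$ halfplanes. Node $w$ stores a buffer for $B_w$ and views of $G_w$ and $X_w$.

If $w$ is in the left subtree of $u$, we call $u$ a \textit{right ancestor} of $w$ and put $\cut(u,w)=(-\infty,t_u)$. If $w$ is in the right subtree, then $u$ is a \textit{left ancestor} and $\cut(u,w)=[t_u,\infty)$. Let $I_w$ be the intersection of $\cut(u,w)$ over all ancestors $u$. An ancestor $u$ is a \textit{deviation} of $w$ for $t$ if $t\notin\cut(u,w)$.

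\begin{lemma}\label{lem:dev}
Let $w$ be the home of $p$ under $c$. If $w$ has $j$ deviations for $t$ in the subtree of $c$, then at least $j\kappa$ points of $P_c$ beat $p$ at $t$.
\end{lemma}
\begin{proof}
Let $u$ be such a deviation, say with $t<t_u$ and $w$ in the right subtree of $u$. As $p\notin K_u$, the at least $\kappa$ points of $K_u$ in the left subtree beat $p$ at $t_u$. They lie to the left of $p$, so they also beat it at $t$. The other case is symmetric. Different deviations supply points from disjoint subtrees.
\end{proof}

Let $\cand(c,t)$ be the set of nodes in the subtree of $c$ that have at most ten deviations for $t$ in that subtree. It is a connected set containing $c$, with at most $h^{11}$ nodes. By Lemma~\ref{lem:dev}, it contains the home under $c$ of every point that is beaten at $t$ by fewer than $11\kappa$ points of $P_c$.

\subsection{Attrition Paths}

Every internal node $u$ has two \textit{attrition paths}, which record how far $G_u$ reaches into its two subtrees. Say that $G_u$ \textit{clears} an internal node $w$ if $q\succeq_{t_w}z'_w$ for some $q\in G_u$.
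\begin{itemize}
\item The left path starts at the left child of $u$. At an internal node $w$, if $t_w\ge t_u$ or $G_u$ clears $w$, it goes left and \textit{attrites} the right child of $w$. Otherwise it goes right.
\item The right path starts at the right child of $u$. At an internal node $w$, if $t_w\le t_u$ or $G_u$ clears $w$, it goes right and \textit{attrites} the left child of $w$. Otherwise it goes left.
\end{itemize}
Both paths end at leaves, and they are computed from the view of $G_u$ in $\bigO(h\log m)$ time. Every node counts the paths that attrite it. A node is \textit{live} if neither it nor any ancestor is attrited. Let $A_w$ be the set of ancestors that have a path through $w$. It contains the parent of $w$, if there is one. Put
\[
J_w=\bigcap_{u\in A_w}\cut(u,w),\qquad Z_w=X_w\cup\bigcup_{u\in A_w}G_u .
\]

\begin{lemma}\label{lem:live}
Let $w$ be live. Then $J_w=I_w$. Moreover $\tp_t(P)\in Z_w$ if $w$ is a leaf and $t\in I_w$, or if $t\in I_c$ for an attrited child $c$ of $w$.
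\end{lemma}
\begin{proof}
Consider an ancestor $u\notin A_w$, by symmetry a right ancestor. Its left path leaves the path to $w$ at some node $v$. As $w$ is live, the left path does not attrite a child there. So it goes right, $w$ is in the left subtree of $v$, we have $t_v<t_u$, and $G_u$ does not clear $v$. In particular $\cut(v,w)\subseteq\cut(u,w)$. Since $v$ is lower than $u$, repeating this step ends at a member of $A_w$. This proves $J_w=I_w$.

For the same $u$ and $v$, Invariant~\iref{in:size} gives $|B_v|>|K_u|$, so there is a point $r\in B_v\setminus K_u$. Every $q\in G_u$ beats $r$ at $t_u$, because $r\in P_u\setminus K_u$. But $r$ beats $q$ at $t_v$, because $G_u$ does not clear $v$. Hence $r$ beats $q$ at every $t<t_v$, and so on all of $I_w$.

Now let $t\in I_w$ and $p=\tp_t(P)$. By Lemma~\ref{lem:dev} the home of $p$ has no deviation for $t$, so it is an ancestor of $w$ or lies in the subtree of $w$. If it is an ancestor, then it belongs to $A_w$ by the previous paragraph, and $p\in Z_w$. Otherwise it suffices to show that $p\in B_w$, for then $p\in X_w$. This is trivial for a leaf.

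So let $t\in I_c$, where $c$ is, say, the right child of $w$ and is attrited by the left path of $u$. Then $t_w\le t<t_u$, so $G_u$ clears $w$ by some point $q$. The home of $p$ is below $u$, so $q$ beats $p$ at $t_u$. If $p\notin B_w$, then $q$ beats $p$ at $t_w$ as well, and hence at $t$. This contradicts the choice of $p$.
\end{proof}

\subsection{Catenating the Chains}

Every node $w$, live or not, maintains the chain of $Z_w$ on $J_w$. To this end we arrange the disjoint sets that form $Z_w$ in a list. First come the sets $G_u$ of the left ancestors in $A_w$, from highest to lowest. Then comes $X_w$, and then the sets $G_u$ of the right ancestors in $A_w$, from lowest to highest. This is the symmetric order of the corresponding nodes, so it is given by their splitting $x$-coordinates. The \textit{domain} of a block of consecutive sets is the intersection of $\cut(u,w)$ over the ancestors $u$ in the block.

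\begin{lemma}\label{lem:order}
Split a block into a front part with union $Y_1$ and a back part with union $Y_2$. The directions $t$ in the domain of the block with $\tp_t(Y_1\cup Y_2)\in Y_1$ form a prefix of the domain.
\end{lemma}
\begin{proof}
Otherwise there are $t<t'$ in the domain whose tops are $q\in Y_2$ and $q'\in Y_1$, respectively. Of the two sets that contain $q$ and $q'$, let $G_u$ be the one with the higher node, where $X_w$ counts as lowest. The point in $G_u$ beats the other one at $t_u$, since the other lies in $P_u\setminus K_u$.

If $q\in G_u$, then $G_u$ follows a lower set in the list, so $u$ is a right ancestor and $t<t'<t_u$. Then $q$ beats $q'$ at $t$ and at $t_u$, and hence at $t'$. If $q'\in G_u$, then $u$ is a left ancestor and $t_u\le t<t'$. Then $q'$ beats $q$ at $t_u$ and at $t'$, and hence at $t$. Both cases are contradictions.
\end{proof}

We store the list in a leaf-oriented AVL tree $M_w$. Each node of $M_w$ holds the chain of its block on the domain of the block. By Lemmas~\ref{lem:merge} and~\ref{lem:order}, inserting, deleting or replacing one set takes $\bigO(\log h\log^2m)=\bigO(\log^3m)$ time. The root of $M_w$ holds the chain of $Z_w$ on $J_w$. Beyond the views that it shares, $M_w$ takes $\bigO(h\log m)$ space.

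Finally, every node $w$ stores a sequence $V_w$. For a leaf, $V_w$ is the chain at the root of $M_w$. For an internal node, $V_w$ is the catenation of one part for each child $c$. If $c$ is not attrited, its part is $V_c$. If $c$ is attrited, its part is the chain at the root of $M_w$, restricted to $J_w\cap\cut(w,c)$. Thus $V_w$ is recomputed in $\bigO(\log m)$ time.

If $w$ is not live, then $V_w$ need not be convex, and we never search in it. It is nevertheless kept up to date by the same rule. It does not depend on the paths that attrite $w$ or its ancestors, so it is ready when they move away.

\begin{theorem}\label{thm:static}
For every live node $w$, the sequence $V_w$ is the chain of $P$ on $I_w$. In particular, the root stores the upper hull of $P$ in a tree of height $\bigO(h+\log m)$.
\end{theorem}
\begin{proof}
We use induction from the leaves. For a leaf and for the part of an attrited child, apply Lemma~\ref{lem:live} and $Z_w\subseteq P$. A child that is not attrited is live, so its part is correct by induction. The intervals of the two children partition $I_w$, so the catenation is the chain on $I_w$. The root is live and its interval is $\mathbb{R}$. Each level of the base tree adds at most two to the height.
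\end{proof}

\section{Dynamic Planar Convex Hulls}\label{sec:dynamic}

An update leaves all fences where they are. Fences and leaves are replaced separately, ahead of need, much as the operation \textsc{Bias} of~\cite{KTT12} restores its inequality. We first describe the operations and then their schedule.

\subsection{Operations}

To \textit{lay} the paths of $u$, we compute and store them, increment the counters of the children they attrite, and insert $G_u$ into $M_w$ for every node $w$ on them. To \textit{withdraw} the paths, we undo this. Either takes $\bigO(h\log^3m)$ time.

\paragraph{\textsc{Update}$(p)$} inserts or deletes $p$. We walk to the leaf of $p$ and find the home $u$ of $p$ on the way. At every node $w$ of this path with $p\in B_w$ we update the buffer. If $w$ is $u$ or an ancestor of $u$, we also update the view of $X_w$ and its entry in $M_w$. We update the view of $G_u$, and if $u$ is internal, we withdraw its paths and lay them anew. The home of no other point changes, so no other attrition path changes. Finally we recompute $V_w$ bottom-up on the path of $p$ and on the old and new paths of $u$. The time is $\bigO(h\log^3m)$.

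\paragraph{\textsc{Choose}$(v)$} finds a new fence for an internal node $v$, using only the fences and buffers strictly below $v$. The new fence satisfies:
\begin{equation}\label{eq:fresh}
\text{$K_v$ has at least $2\kappa$ points in each child,}\qquad |K_v|\le7\kappa,\qquad 9\kappa<|B_v|\le11\kappa .
\end{equation}
Hence it satisfies \iref{in:wit} and \iref{in:size} for the next $\kappa$ updates through $v$. The operation also returns views that together hold the new set $B_v$.

\begin{lemma}\label{lem:choose}
\textsc{Choose} takes $\bigO(h^{184})$ time. The views that it returns occupy $\bigO(\kappa)$ words and can be listed in $\bigO(\kappa)$ time.
\end{lemma}
\begin{proof}
Fix a direction $t$. For each child $c$ of $v$ and each $w\in\cand(c,t)$, consider the points whose home under $c$ is $w$. They form the intersection of $B_w$ with at most $h$ halfplanes. These sets are disjoint, and their union $C$ contains the first $11\kappa$ points of $P_v$ in the order $\succ_t$.

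We sketch each such $B_w$ with $D=\lceil40\log_2h\rceil$, and keep the sketch points that lie in the corresponding halfplanes. This gives a weighted set $\Sigma$ of $\bigO(h^{91})$ points, which we compute and sort by $\succ_t$ in $\bigO(h^{92})$ time. Let $\eta=\kappa/100$. Since $0.78^D\le h^{-14}$, the errors sum to $\bigO(h^{12}\cdot h^{-14}m)=\bigO(\kappa/h)\le\eta$. So for either child and every $z$, the weight of the points $p\succeq_tz$ of $\Sigma$ in that child is within $\eta$ of the number of such points of $C$. Every single weight is at most $\eta$.

For $j\in\{6\kappa,10\kappa\}$, let $z_j$ be the first point of $\Sigma$ at which the accumulated weight reaches $j$. The number of points $p\succeq_tz_j$ of $C$ is within $3\eta$ of $j$, and so less than $11\kappa$. Therefore these are all the points $p\succeq_tz_j$ of $P_v$. Let $\rho(t)$ be the number of points of the right child among the first $6\kappa$ points of $P_v$. Let $\tilde\rho(t)$ be the weight of the points $p\succeq_tz_{6\kappa}$ of $\Sigma$ in the right child. Then $|\tilde\rho(t)-\rho(t)|\le4\eta$. Call $t$ \textit{good} if $|\tilde\rho(t)-3\kappa|\le4\eta$. For a good $t$, the fence $(t,z_{6\kappa},z_{10\kappa})$ satisfies~\eqref{eq:fresh}.

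When two points change their order, the one further right moves ahead, so $\rho$ is nondecreasing. By \iref{in:leaf} it runs from $0$ to $6\kappa$. It does so in unit steps, since no three points are collinear. Hence $\rho(t^*)=3\kappa$ for some $t^*$, and $t^*$ is good.

We find a good direction by parametric search~\cite{Meg83}. The computation of $\tilde\rho(t)$ depends on $t$ only through $\bigO(h^{92})$ tests ``$t\ge\tau$'', where $\tau$ is the direction of a fence or a breakpoint of two sketch points. We simulate it for the unknown $t^*$. At each test we compute $\tilde\rho(\tau)$, and we stop if $\tau$ is good. Otherwise $\rho(\tau)-3\kappa$ is nonzero and has the sign of $\tilde\rho(\tau)-3\kappa$, which decides the test.

Suppose that the simulation ends without stopping. If some tested value is below $t^*$, then the largest one has the same run as $t^*$ and is good, a contradiction. If none is, then all sufficiently small $t$ have the same run as $t^*$ and are good, although $\rho(t)=0$ for them. So we stop, after $\bigO(h^{184})$ time.

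For the good direction $t$ we slice each of the $\bigO(h^{11})$ sets that form $C$ with the additional halfplane $p\succeq_tz_{10\kappa}$. A slice with $\bigO(h)$ halfplanes takes $\bigO(h^2m^{0.82}\log m)=\bigO(h^{167})$ time. The views consist of $\bigO(h^{178})$ new words and of shared subtrees with $\bigO(\kappa)$ points in total.
\end{proof}

\paragraph{\textsc{Repair}$(U,U')$} exchanges the top of the base tree. Here $U$ is a set of $\bigO(h)$ nodes that is closed under ancestors. It is replaced by a set $U'$ of $\bigO(h)$ nodes that already have buffers and satisfy \iref{in:wit}--\iref{in:leaf}. The $\bigO(h)$ subtrees that hang off $U$ hang off $U'$ unchanged. Let $W$ be the union of the sets $\cand(c,t_u)$, over the roots $c$ of these subtrees and the old and new directions $t_u$ of the nodes in $U\cup U'$. Then $|W|=\bigO(h^{13})$.

We withdraw the paths of the nodes in $U\cup W$ and exchange $U$ for $U'$. For each $w\in U'\cup W$ we slice new views of $G_w$ and $X_w$ and put $X_w$ into $M_w$. Then we lay the paths of these nodes. Finally we recompute $V$ bottom-up at all nodes that were touched and at their ancestors.

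\begin{lemma}\label{lem:repair}
\textsc{Repair} restores the structure of Section~\ref{sec:attrition} in $\bigO(h^{180})$ time.
\end{lemma}
\begin{proof}
Let $w$ lie in the hanging subtree with root $c$, and suppose that some point $p$ enters or leaves $X_w$. Then the home of $p$ under $c$ is $w$ or lies below $w$, and $p$ belongs to an old or new set $K_u$ of an ancestor $u$ of $c$. By \iref{in:size}, fewer than $8\kappa$ points of $P_c$ beat $p$ at $t_u$. So the home of $p$ under $c$ is in $\cand(c,t_u)$, and therefore so is $w$.

Hence every node $w\notin U'\cup W$ keeps $X_w$ and $G_w=X_w\cap K_w$. The fences in its subtree are unchanged, so it also keeps its paths. The time is dominated by $\bigO(h^{13})$ slices.
\end{proof}

\paragraph{\textsc{Serve}$(v)$} advances the replacement of the fence of an internal node $v$. If $v$ has a finished \textit{job}, we install the fence and the buffer of the job by \textsc{Repair}, where $U$ is the path from the root to $v$. If $v$ now has no job, we call \textsc{Choose}$(v)$ and start one. The time is $\bigO(h^{184})$.

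A job is carried out by the updates that pass through $v$, each of which spends $\bigO(\log^3m)$ time on it. During the first $\Delta/2$ of them, the job lists the returned views and builds a buffer for the new set $B_v$. Meanwhile it queues the updates that fall into this set. During the next $\Delta/2$, it applies two queued updates at a time. It is then finished, and it keeps its buffer up to date until it is installed. The views are persistent, so jobs do not interfere with one another or with changes below $v$.

\paragraph{\textsc{Renew}$(w)$} takes a leaf $w$ and an adjacent leaf, if there is one. Their $s\le10\lambda$ points are distributed evenly over $\max(1,\lfloor s/(2\lambda)\rfloor)$ new leaves. A new leaf has at most $4\lambda$ points, and at least $2\lambda$ unless it is the root. This amounts to $\bigO(1)$ leaf insertions and deletions in the AVL tree.

Let $U$ be the set of the $\bigO(h)$ nodes whose subtrees change. We discard them together with their jobs, and create their replacements $U'$ bottom-up. A new leaf gets a buffer by \textsc{Build}. A new internal node gets a fence by \textsc{Choose} and a buffer by an immediate \textsc{Build}. Then we call \textsc{Repair}$(U,U')$. The time is $\bigO(\lambda\log m+h\kappa\log m+h^{185})=\bigO(\Delta h\log m)$.

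\subsection{Scheduling the Operations}

The updates are divided into \textit{rounds} of at most $\Delta$ updates. Every node has a counter, zero at its creation, which each update through the node increments. After every $\Delta/h^2$ updates we \textit{select} an internal node with the largest counter and reset that counter. Each round is followed by \textit{maintenance}: we \textsc{Serve} the at most $h^2$ nodes selected in the round, and then \textsc{Renew} a leaf with the largest counter. Maintenance takes $\bigO(\Delta h\log m)$ time.

\begin{lemma}\label{lem:sched}
Starting from a single empty leaf, this schedule maintains \iref{in:wit}--\iref{in:leaf}.
\end{lemma}
\begin{proof}
The leaf counters grow by at most $\Delta$ per round in total. By Lemma~\ref{lem:cups} none exceeds $\Delta(2+\ln N)\le\lambda$. So a leaf receives at most $\lambda$ updates during its life, which gives \iref{in:leaf}.

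Between two selections, the internal counters grow by at most $\Delta/h$ in total, so none exceeds $\Delta$. A selected node is served within $\Delta$ further updates. Thus an internal node receives at most $2\Delta$ updates before its first service and between two services.

We now count only the updates through this node. A job is finished after $\Delta$ updates, and hence installed within $3\Delta$ updates of its start. The next job starts at that moment. So a fence is replaced within $6\Delta=\kappa$ updates of being chosen. A fence chosen by \textsc{Renew} is replaced within $5\Delta$ updates. Now \iref{in:wit} and \iref{in:size} follow from~\eqref{eq:fresh}.
\end{proof}

\begin{theorem}\label{thm:main}
There is a deterministic data structure of size $\bigO(n)$ that maintains the explicit convex hull of $n$ planar points in $\bigO(\log n(\log\log n)^3)$ worst-case time per insertion or deletion. It returns the area, the perimeter and the number of vertices in $\bigO(1)$ time. It answers extreme point, tangent, containment, line intersection, rank and select queries in $\bigO(\log n)$ time, and reports $k$ consecutive vertices in $\bigO(\log n+k)$ time.
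\end{theorem}
\begin{proof}
We first fix $N$ and run two independent copies of the structure on the same updates. Their rounds have length $\Delta$, except that the first round of the second copy has length $\Delta/2$. During the first quarter of a round, a copy performs the maintenance of its previous round and queues the arriving updates. During the second quarter it processes two updates per arrival, and so catches up. During the second half it is \textit{on duty} and processes each update at once. The second copy is on duty throughout its short first round.

The copies are half a round apart, so one of them is always on duty. By Lemma~\ref{lem:sched} and Theorem~\ref{thm:static}, its root holds the upper hull. For each arriving update, a copy runs \textsc{Update} at most twice, including the work on $\bigO(h)$ jobs and counters, and does an $\bigO(1/\Delta)$ fraction of one maintenance. This takes $\bigO(h\log^3m)=\bigO(\log N(\log\log N)^3)$ time.

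By \iref{in:leaf} there are $\bigO(1+N/\lambda)$ nodes. Each holds at most two buffers, two views, the data of one job, two paths, $M_w$ and $V_w$. These take $\bigO(m)=\bigO(\lambda)$ words beyond what is shared with the current data of other nodes. As $\lambda=\bigO(N)$, the space is $\bigO(N)$.

We keep $N=\Theta(n)$ by global rebuilding~\cite{O83}. A structure for the next value of $N$ is filled by a constant number of insertions per update, while the old one remains in use.

The lower hull is maintained symmetrically. With edge lengths and trapezoid areas as weights, the two roots give the perimeter, the area and the number of vertices. The searches descend trees of height $\bigO(\log n)$. Every internal node of these trees has two children, so $k$ consecutive leaves are listed in $\bigO(\log n+k)$ time.
\end{proof}

\paragraph{Maximal Points}
A point is \textit{maximal} if no other point is at least as large in both coordinates. The queues of~\cite{KTT12} list the maximal points but do not count them, since they do not know how many of their elements are attrited.

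\begin{corollary}
For $n$ points in the positive quadrant, the number of maximal points and the area that they dominate in the quadrant can be maintained in $\bigO(n)$ space and $\bigO(\log n(\log\log n)^3)$ worst-case time per update.
\end{corollary}
\begin{proof}
Map $(x,y)$ to $(-R^{-x},-R^{-y})$ for a symbolic $R\to\infty$, applying the perturbation of Section~\ref{sec:prel} afterwards. The sign of a constant-degree polynomial in the new coordinates is found by comparing $\bigO(1)$ exponents of $R$.

The image of a maximal point $p$ is the unique maximizer of $R^{x_p}X+R^{y_p}Y$ over the images $(X,Y)$. Indeed, its value is $-2$, while every other value tends to $-\infty$. The image of a non-maximal point maximizes no linear function with two positive coefficients. So the maximal points are the rightmost highest vertex of the upper hull and the vertices after it.

Give an edge from $p$ to $q$ the weights $1$ and $(x_q-x_p)y_q$ if $y_p>y_q$, and weights zero otherwise. The two totals, together with the contribution of the first maximal point, are the required values.
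\end{proof}

\section{Conclusion}\label{sec:concl}

Deferring attrition removes nearly all of the second logarithm from the update time of an explicit planar convex hull, deterministically and in the worst case. The resulting bound is within a factor $\bigO((\log\log n)^3)$ of the lower bound of~\cite{BJ19}.

We do not know whether $\bigO(\log n)$ worst-case time is attainable for an explicit hull. The extra factor arises only in the buffers and in the trees $M_w$, both of polylogarithmic size. Our hull tree has height $\bigO(\log n)$, whereas that of~\cite{OL81} has height logarithmic in the number of hull vertices, and it would be interesting to match this. It also remains open to obtain similar bounds with buffers small enough to be practical.

\end{document}
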